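\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\def\cmc/{\textsc{cmc}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\S}{\mathbb S}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\area}{\operatorname{area}}

\begin{document}

\title[Periodic constant mean curvature surfaces of genus two]
{Periodic constant mean curvature surfaces\\ of genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the almost embedded surfaces of genus two and nonzero constant
mean curvature in all flat three-tori, assuming no symmetry. They are doubly
periodic, and correspond bijectively to the spherical tori with one conical
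point. Their moduli space is connected, and includes surfaces with no center
of symmetry. As an application, every isoperimetric region in the product of
a flat two-torus and a line is centrally symmetric.
\end{abstract}

\maketitle

A region of given volume and least perimeter in a flat three-torus is bounded
by a surface of constant mean curvature, which lifts to a periodic surface in
$\R^3$. We study the case of nonzero mean curvature, and write \cmc/ for the
normalization in which the principal curvatures have sum one. By a
\emph{periodic surface} we mean a closed connected surface $\Sigma$ immersed
in the quotient of $\R^3$ by a discrete group of translations; its genus is
that of $\Sigma$. Following Alexandrov~\cite{al}, we call it \emph{almost
embedded} if the immersion extends to a compact three-manifold $W$ with
boundary $\Sigma$, lying on the mean convex side. This class includes all
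embedded periodic \cmc/ surfaces.

In genus zero and one, Alexandrov reflection leaves only the sphere and the
Delaunay unduloids. The first examples of genus two were the square and
hexagonal doubly periodic surfaces found by Lawson~\cite{law} in 1970. His
conjugate surface method was developed by Karcher~\cite{kar} and
Gro\ss e-Brauckmann~\cite{kgb}, and gives families of such surfaces with
many mirror planes. Ritor\'e~\cite{rit} obtained further examples from
harmonic maps, and symmetric families have been computed by loop group
methods~\cite{bhs,hht}.

Genus two is also the unresolved case of the isoperimetric problem in the
product of a flat two-torus and a line. By work of Ritor\'e and
Ros~\cite{rr,ros}, a solution other than a ball, a cylinder or a slab has
boundary of genus two. It was conjectured that this never
happens~\cite{hprr}, but recent numerical work of Heller, Heller and
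Traizet~\cite{hht} finds a better competitor in Lawson's hexagonal family. To
our knowledge, no classification of the genus-two surfaces has been available.

In this paper we give one. We use the idea by which Gro\ss e-Brauckmann,
Kusner and Sullivan classified the \cmc/ surfaces of genus zero with three
ends~\cite{gks1,gks2}, and later with coplanar ends~\cite{gks3}: half of the
surface has a minimal cousin in $\S^3$, whose Hopf projection is a spherical
metric. In their setting the half is simply connected. In ours it is not, so
a period problem arises. It turns out that the periods always close.

We first fix the two moduli spaces. Let $\Lambda$ be the group of periods of
an almost embedded periodic \cmc/ surface $\Sigma$ of genus two. The map
$\pi_1\Sigma\to\pi_1W$ is onto, since otherwise a shortest essential arc in
$(W,\Sigma)$ would have negative second variation. So $W$ lifts to
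$\R^3/\Lambda$, where we shall always place it. The image of $H_1(\Sigma)$ in
$H_1(W)$ has rank two, so $\Lambda$ has rank at most two, and we rotate it
into the horizontal plane. Let $\M$ be the space of these surfaces, with
$\Lambda$ free to vary, up to reparametrization, translation, and rotation
about vertical axes. It carries the topology of smooth convergence.

A \emph{spherical torus} will mean an oriented torus with a metric of
curvature one which is smooth except at one conical point. Let $\T$ be the
space of spherical tori, of all cone angles, up to oriented isometry. As
in~\cite{emp}, $T_j\to T$ means that there are oriented homeomorphisms
$T\to T_j$, matching the conical points, whose bi-Lipschitz constants tend
to one.

\begin{maintheorem}
Every almost embedded periodic \cmc/ surface of genus two is doubly periodic,
and has a horizontal mirror which it meets in a single closed curve. These
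surfaces are classified by spherical tori with one conical point: Hopf
projection of the conjugate cousin defines a homeomorphism
$\Psi\colon\M\to\T$. If the mirror curve of $\Sigma$ has length $L$, then
$\Psi(\Sigma)$ has area $L$ and cone angle $2\pi+L$.
\end{maintheorem}

Since Eremenko, Mondello and Panov~\cite{emp} have described the spherical
tori in terms of spherical triangles, the theorem determines $\M$ explicitly.

The proof has four parts, following a review of cousins in Section~1. First
we solve the period problem, by means of a pointwise bound on the principal
curvatures. Next we define $\Psi$ and prove that it is injective. Then we show
it is surjective, and finally that it is a homeomorphism. The last section
draws consequences for symmetry and for the isoperimetric problem.

\section{Upper halves and their cousins}

Write a \cmc/ immersion as $f=(z,h)$ and its outward normal as $N=(n,\nu)$,
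where $z$ and $n$ are horizontal. We orient the surface by $N$, and denote the
metric by $g$, its area form by $\mathrm{vol}_g$, its Hodge star by $*$, and
the shape operator $dN$ by $A$. Then $\operatorname{tr}A=1$ and
\begin{equation}\label{basic}
\Delta h=-\nu,\qquad \Delta\nu=-|A|^2\nu,\qquad
\nabla\nu=A\nabla h,\qquad |\nabla h|^2=1-\nu^2 .
\end{equation}

Alexandrov reflection in horizontal planes~\cite{al,kks} applies to any
$\Sigma\in\M$, because $W$ is compact. It shows that, after a vertical
translation, $\Sigma$ is the double of $\{h\ge0\}$ by reflection in the plane
$h=0$, and that $\nu>0$ where $h>0$. We also need to consider upper halves
whose periods are not yet known to close.

\begin{definition}
A \emph{half} is a compact connected oriented surface $\bar D$, with interior
$D$ and nonempty boundary, together with a smooth \cmc/ immersion $f$ of its
universal cover, such that $h,\nu>0$ in the interior and $h=\nu=0$ on the
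boundary. We require the deck transformations to act on $f$ by
orientation-preserving motions of the horizontal plane. This action is the
\emph{holonomy}.
\end{definition}

The quantities $g$, $A$, $h$ and $\nu$ descend to $\bar D$. Along
$\partial D$ the inner conormal is $\nabla h$, and the boundary is both a
geodesic and a curvature line. By the Hopf boundary lemma, $\nu$ has positive
conormal derivative there.

Part (a) of the next lemma is Lawson's cousin construction in the first-order
form of~\cite{gks2}. We write it in $SO(3)$ rather than $\S^3$, so that the
Hopf projection becomes $R\mapsto Re$, with $e$ the upward unit vector.
Equation~\eqref{BI} describes spacelike graphs of constant mean curvature in
a Lorentzian product; its relation to the minimal cousin is an instance of
the generalized Calabi duality of~\cite{lm}.

\begin{lemma}\label{cousin}
\textup{(a)} On a \cmc/ surface with $\nu>0$, the metric
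$\sigma=\nu^2g+dh^2$ has curvature one and area form $\nu\,\mathrm{vol}_g$.
With respect to $\sigma$ we have $|\nabla h|^2=1-\nu^2$ and
\begin{equation}\label{BI}
\Div\frac{\nabla h}{\sqrt{1-|\nabla h|^2}}=-1 .
\end{equation}

\textup{(b)} Conversely, let $\sigma$ be a metric of curvature one on a simply
connected oriented surface, and let $h$ be a smooth solution of~\eqref{BI}
with $|\nabla h|<1$. Then $(\sigma,h)$ arises in this way from a \cmc/
immersion, unique up to orientation-preserving horizontal motions.
\end{lemma}

\begin{proof}
Given an $\R^3$-valued form $\alpha=a\,ds+b\,dt$, the system
$dR(v)=R(\alpha\times v)$, $v\in\R^3$, can be solved locally for $R\in SO(3)$
exactly when
\begin{equation}\label{MC}
b_s-a_t+a\times b=0 .
\end{equation}
In that case $\Phi=Re$ satisfies $d\Phi=R(\alpha\times e)$. It pulls back the
metric of $\S^2$ to $|\alpha|^2-\langle\alpha,e\rangle^2$, and the area form
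to $\langle a\times b,e\rangle\,ds\wedge dt$.

(a) In conformal coordinates the \cmc/ equation is
$f_{ss}+f_{tt}=-f_s\times f_t$. This is~\eqref{MC} for
$\alpha=*df=-f_t\,ds+f_s\,dt$. Thus $\Phi$ is an oriented local isometry for
$g-(*dh)^2=\sigma$. In an oriented $g$-orthonormal coframe with
$dh=\sqrt{1-\nu^2}\,\eta_1$ we have $\sigma=\eta_1^2+\nu^2\eta_2^2$. Hence
$|dh|^2_\sigma=1-\nu^2$ and $*_\sigma dh=\nu\,{*dh}$, so that~\eqref{BI} is
the first equation of~\eqref{basic}.

(b) Put $\nu=(1-|dh|_\sigma^2)^{1/2}$. Let $\Phi$ be an oriented developing
map for $\sigma$, lift it to a frame $R$ with $Re=\Phi$, and let $\alpha$ be
the corresponding form. By~\eqref{MC} and~\eqref{BI}, the forms
$\langle\alpha,e\rangle$ and $\nu^{-1}{*_\sigma dh}$ have the same exterior
derivative. Turning the frame about $e$ through an angle $\psi$ adds $d\psi$
to the first, so we can make them equal. This determines $\alpha$ up to a
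constant rotation about $e$.

Now $g:=|\alpha|^2$ equals $\nu^{-2}(\sigma-dh^2)$, and
$\langle\alpha,e\rangle=*dh$. In conformal coordinates for $g$ we have
$|a|=|b|$ and $a\perp b$. Differentiating these relations and
using~\eqref{MC}, we find that $a_s+b_t$ is orthogonal to $a$ and $b$. Its
vertical component vanishes, because $d{*}{*}dh=0$, whereas that of
$a\times b$ is positive. So $a_s+b_t=0$. Therefore $\alpha=*df$ for a
conformal immersion $f$ with height $h$, and $f$ is \cmc/ by~\eqref{MC}. Any
immersion inducing $(\sigma,h)$ gives such a frame by (a), which proves
uniqueness.
\end{proof}

\section{The period problem}

Denote the principal curvatures by $\frac12\pm k$, with $k\ge0$. The sphere
which is tangent to a half at a given point and centered on the mirror has
curvature $\nu/h$. We compare this with the larger principal curvature. The
comparison is in the spirit of those made by Brendle~\cite{bre} and by
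Andrews and Li~\cite{anli} for tori in $\S^3$; the function $P$ below is the
one used in the classical height estimate~\cite{ser}.

\begin{proposition}\label{ineq}
On a half with negative Euler characteristic,
$$\nu\ \ge\ \bigl(\tfrac12+k\bigr)h ,$$
and the inequality is strict somewhere.
\end{proposition}

\begin{proof}
The Gauss curvature is $K=\frac14-k^2$, so $k\not\equiv0$ by Gauss--Bonnet.
The Hopf differential is real along $\partial D$, and extends holomorphically
to the double of $\bar D$, which has genus at least two. So $\bar D$ has
finitely many umbilics, and at least one. Away from them, $\Delta\log k=2K$.

Set $P=\nu-h/2$. From~\eqref{basic},
\begin{equation}\label{P}
\Delta P=-2k^2\nu,\qquad \nabla P=\bigl(A-\tfrac12\bigr)\nabla h,\qquad
|\nabla P|=k\,|\nabla h| .
\end{equation}
Since $P$ vanishes on $\partial D$, it is positive on $D$ and has positive
inner conormal derivative. By~\eqref{P} this derivative equals $k$. Thus
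$w=P/h$ extends to a positive continuous function on $\bar D$, with $w=k$ on
$\partial D$. In particular the umbilics are interior.

Using $\nu=(w+\frac12)h$, we compute
\begin{align*}
\Delta\log w
&=-\frac{2k^2\nu}{P}-\frac{k^2|\nabla h|^2}{P^2}
  +\frac{\nu}{h}+\frac{|\nabla h|^2}{h^2}\\
&=2K+\Bigl(1-\frac{k^2}{w^2}\Bigr)\Bigl(w+\frac{|\nabla h|^2}{h^2}\Bigr).
\end{align*}
So $\log(w/k)$ has negative Laplacian wherever it is negative. It vanishes on
$\partial D$ and tends to $+\infty$ at the umbilics. It can have no negative
minimum, and hence $w\ge k$. At an umbilic, $w>0=k$.
\end{proof}

Let $\xi=z-(h/\nu)\,n$ be the point where the normal line meets the mirror.
This is a smooth map from the universal cover of $\bar D$ to $\R^2$, with the
same holonomy as $z$. The components of $\nu\xi=\nu z-hn$ are the Jacobi
fields of rotations about the two horizontal axes, and $\nu$ is a Jacobi
field too. Therefore the $\R^2$-valued form
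$$\omega=(\omega_1,\omega_2):=\nu^2\,{*d\xi}
 =\nu\,{*d(\nu\xi)}-\nu\xi\,{*d\nu}$$
is closed. It vanishes on the boundary, and transforms by the linear part of
the holonomy.

Modulo $N$, the differential of $f-(h/\nu)N$ is $df\circ(I-hA/\nu)$. Taking
the determinant with $N$ gives
$\nu\,d\xi_1\wedge d\xi_2=\det(I-hA/\nu)\,\mathrm{vol}_g$. Under the
hypothesis of Proposition~\ref{ineq} we conclude that
\begin{equation}\label{pos}
\int_D\omega_1\wedge\omega_2=\int_D\nu\,\det(\nu I-hA)\,\mathrm{vol}_g>0 .
\end{equation}

\begin{proposition}\label{periods}
The holonomy of a half with Euler characteristic $-1$ consists of
translations if and only if $\bar D$ is a torus with one hole. In that case
it maps $H_1(\bar D;\Z)$ isomorphically onto a lattice in $\R^2$.
\end{proposition}

\begin{proof}
If $\bar D$ is not a one-holed torus, it is a pair of pants. Suppose that it
is a pair of pants with translational holonomy. Then $\omega$ descends to
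$\bar D$. It is exact, since the boundary curves generate homology. Stokes'
theorem gives $\int\omega_1\wedge\omega_2=0$, contrary to~\eqref{pos}.

Now let $\bar D$ be a one-holed torus, and write $\omega=dF$ on the universal
cover. The deck transformations act on $F$ by plane motions, with the same
linear parts as the holonomy. The boundary loop is the commutator of two
generators of $\pi_1\bar D$, so it acts by a translation. It preserves a
boundary line on which $F$ is constant, so this translation is zero. Thus the
motions commute.

If one of them were a nontrivial rotation, all would fix its center, which we
could take to be the origin. Then $\frac12(F_1\,dF_2-F_2\,dF_1)$ would descend
to a primitive of $\omega_1\wedge\omega_2$ on $\bar D$ vanishing on the
boundary. This again contradicts~\eqref{pos}. So the holonomy consists of
translations.

Finally, suppose a nonzero linear function $\ell$ on $\R^2$ annihilates these
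translations. Then $\ell(\xi)$ descends to $\bar D$, and
$$\int_D\nu^2\,|d\ell(\xi)|^2\,\mathrm{vol}_g
 =\int_D d\ell(\xi)\wedge\ell(\omega)=0 .$$
Hence $\ell(\omega)=0$, which contradicts~\eqref{pos} once more. So the two
generators of $H_1(\bar D;\Z)$ act by independent translations.
\end{proof}

\begin{corollary}\label{double}
The surfaces in $\M$ are exactly the doubles of those halves which are
one-holed tori. In particular each is doubly periodic, with one mirror curve.
\end{corollary}

\begin{proof}
The upper half of $\Sigma\in\M$ has Euler characteristic $-1$ and
translational holonomy, so Proposition~\ref{periods} applies. Conversely, a
one-holed torus half has a holonomy lattice $\Lambda$, and reflection extends
it to a closed \cmc/ surface of genus two in $\R^3/\Lambda$. This surface
bounds
$$W=\{(q,y):q\in\bar D,\ |y|\le h(q)\},$$
mapped by $(q,y)\mapsto(z(q),y)$. The map is an immersion over $D$, since
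$\nu>0$. Near a point of $\partial D$ the surface is a graph over its vertical
tangent plane. The graph is even in the height, and strictly concave in that
direction because $\nu$ has positive conormal derivative. So there the map
identifies $W$ with the mean convex side of the graph.
\end{proof}

\section{The classifying map}

Karcher~\cite{kar} observed that horizontal mirror curves are conjugate to
Hopf fibers, so that the Hopf projection collapses them. We need to know the
resulting singularity.

\begin{lemma}\label{cone}
When the boundary curves of a half are collapsed to points, $\sigma$ has a
conical singularity at each of these points. The area of $\sigma$ is the
length of $\partial D$.
\end{lemma}

\begin{proof}
Take conformal coordinates with $t\ge0$ near a boundary curve $t=0$. There
$f_t$ is vertical and $f_s$ is horizontal, so $\Phi_s=0$ and $\Phi_t\ne0$.
Thus $\Phi$ has a constant boundary value $\Phi_0$, and
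$\exp_{\Phi_0}^{-1}\Phi=tV$ with $V$ smooth and nonzero. The polar coordinates
$(r,\varphi)$ about $\Phi_0$ therefore pull back to functions which are smooth
up to $t=0$, with $r_t>0$ there. Since
$\sin r\,dr\wedge d\varphi=\nu\,\mathrm{vol}_g$ and $\nu_t>0$, we get
$\varphi_s\ne0$ at $t=0$.

Going once around the curve changes $\Phi$ by a rotation fixing $\Phi_0$. This
preserves $r$ and adds a constant to $\varphi$, which is nonzero by
monotonicity. So a collar of the curve is a standard cone, with
$\sigma=dr^2+\sin^2r\,d\varphi^2$. For the area, integrate $\Delta h=-\nu$
over $D$.
\end{proof}

For $\Sigma\in\M$ we define $\Psi(\Sigma)$ to be the upper half with its
boundary collapsed and with the metric $\sigma$. It lies in $\T$ by
Corollary~\ref{double} and Lemma~\ref{cone}. Its area is $L$, so its cone
angle is $2\pi+L$ by Gauss--Bonnet.

\begin{proposition}\label{inj}
On a spherical torus with conical point $p$, equation~\eqref{BI} has at most
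one smooth solution away from $p$ which tends to zero at $p$. Consequently
$\Psi$ is injective.
\end{proposition}

\begin{proof}
The map $X(v)=v/\sqrt{1-|v|^2}$ has positive definite derivative $DX$ on the
open unit disk. So the difference of two solutions satisfies a linear elliptic
equation with no term of order zero. By the strong maximum principle it
vanishes. Thus $\Psi(\Sigma)$ determines $h$, and Lemma~\ref{cousin}(b) then
determines $\Sigma$.
\end{proof}

\section{Surjectivity}

Fix $T\in\T$, with metric $\sigma$ and conical point $p$, and let $r$ be the
distance from $p$. The cone angle exceeds $2\pi$, by Gauss--Bonnet.

We claim that $r<\pi$ everywhere. Otherwise the exponential map at a farthest
point gives a local isometry from the once-punctured sphere into
$T\setminus\{p\}$, and this extends continuously over the puncture. The
puncture cannot go to $p$, since small circles about it would cover longer
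circles about $p$. So we get a local isometry from $\S^2$ to the noncompact
connected surface $T\setminus\{p\}$, which is impossible.

We first solve~\eqref{BI}. The general Dirichlet theory for equations of this
kind goes back to Bartnik and Simon~\cite{bs}, but here a direct argument is
available.

\begin{lemma}\label{exist}
Equation~\eqref{BI} has a smooth positive solution on $T\setminus\{p\}$, with
$|\nabla h|<1$, which tends to zero at $p$.
\end{lemma}

\begin{proof}
For small $\varepsilon>0$ and $\tau\in[0,1]$, consider the problem
$$\Div X(\nabla u)=-\tau\ \text{ on }T_\varepsilon=\{r\ge\varepsilon\},
\qquad u=0\ \text{ on }\partial T_\varepsilon ,$$
among functions smooth up to the boundary with $|\nabla u|<1$. Any solution
is nonnegative.

On the round sphere, the function $\beta(r)=2\sin(r/2)$ of the distance from a
point solves~\eqref{BI}. Suppose $u-\beta(r)$ attains its maximum over
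$T_\varepsilon$ at an interior point $q$. Since $r(q)<\pi$, the geodesics from
$p$ close to a minimizing one define a smooth spherical distance function
$r_q\ge r$ near $q$, with equality at $q$. Then $u-\beta(r_q)$ has a local
maximum at $q$. As $u$ is a subsolution of~\eqref{BI}, this difference is
constant near $q$, and hence so is $u-\beta(r)$. Thus the maximum is also
attained on the boundary, and
\begin{equation}\label{barrier}
0\le u\le\beta(r)-\beta(\varepsilon).
\end{equation}
In particular $|\nabla u|\le\cos(\varepsilon/2)$ on $\partial T_\varepsilon$.
Differentiating the equation and using that $\sigma$ has curvature one gives
$$\tfrac12\Div\bigl(DX\,\nabla|\nabla u|^2\bigr)
=\operatorname{tr}\bigl(DX\,(\nabla^2u)^2\bigr)
+\langle X(\nabla u),\nabla u\rangle\ge0 ,$$
so the gradient bound holds throughout $T_\varepsilon$. The equation is
therefore uniformly elliptic, and the H\"older gradient and Schauder
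estimates~\cite[Chapters 6 and 13]{gt} bound all derivatives of $u$,
independently of $\tau$. The linearized Dirichlet problem is invertible. By
the continuity method, starting from $u=0$ at $\tau=0$, we get a solution
$h_\varepsilon$ for $\tau=1$.

The functions $h_\varepsilon$ are positive in the interior and increase as
$\varepsilon$ decreases, by the maximum principle. By Lemma~\ref{cousin}(b)
each is locally the height of a \cmc/ surface. So~\eqref{P} shows that
$\nu-h_\varepsilon/2$ is superharmonic for the metric of that surface. It is
positive on the boundary, whence
$$\sqrt{1-|\nabla h_\varepsilon|^2}\ \ge\ h_\varepsilon/2 .$$
This gives ellipticity on compact subsets of $T\setminus\{p\}$, uniformly as
$\varepsilon\to0$. So $h_\varepsilon$ converges smoothly there to a positive
solution $h$, and $h\le\beta(r)$ by~\eqref{barrier}.
\end{proof}

Next we open the conical point into a mirror curve. Conformal parametrization
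by an annulus is a familiar approach to isolated singularities of spacelike
surfaces; see~\cite{gjm}. We use the interior estimate of
Heinz~\cite[Section 2.2]{dht}, in the following form. If a smooth map $U$ from
a plane disk of radius $\rho$ to $\R^4$ satisfies $|\Delta U|\le2|\nabla U|^2$
and $|U|\le\frac14$, then $|\nabla U|\le C\rho^{-1}\sup|U|$ at the center,
where $C$ is an absolute constant.

\begin{lemma}\label{open}
The solution of Lemma~\ref{exist} is the height function of a half with
interior $T\setminus\{p\}$ and spherical metric $\sigma$.
\end{lemma}

\begin{proof}
Lemma~\ref{cousin}(b) gives an equivariant \cmc/ immersion $f$ of the
universal cover of $T\setminus\{p\}$, with $h,\nu>0$. We must supply the
boundary. Choose $r_0\le\frac18$ so that $\{r<2r_0\}$ is a standard cone. With
the conformal structure of $g$, the annulus $\{0<r<r_0\}$ is not a punctured
disk, because the positive superharmonic function $h$ tends to zero at $p$. So
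it is conformal to $(\R/\Z)\times(0,\mu)$ for some finite $\mu$, with $p$
corresponding to $t=0$. Write $g=\lambda(ds^2+dt^2)$.

On the strip $\R\times(0,\mu)$ put $U=(\Phi-\Phi_0,h)$, where $\Phi_0$ is the
developed image of $p$. Since $h\le r$, we have $|U|\le\frac14$, and $U\to0$
uniformly as $t\to0$. In the notation of Lemma~\ref{cousin}, with derivatives
now taken in the flat metric,
$$|\nabla U|^2=2\lambda,\qquad \Delta h=-\nu\lambda,\qquad
\Delta\Phi=R\bigl(a\times(a\times e)+b\times(b\times e)\bigr).$$
Hence $|\Delta U|\le2|\nabla U|^2$ and $\Delta|U|^2\ge|\nabla U|^2$. For each
unit vector $v\in\R^4$, the function $\langle v,U\rangle+2|U|^2$ is therefore
subharmonic. It is bounded by $1$ and vanishes at $t=0$, so it is at most
$t/\mu$. Thus $|U|\le t/\mu$. Heinz's estimate on disks of radius $t$ gives
\begin{equation}\label{lip}
|\nabla f|=|\nabla U|\le 2C/\mu\qquad\text{for }0<t\le\mu/2 .
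\end{equation}

So $f$ is Lipschitz up to $t=0$. Moreover $U$ has bounded Laplacian and zero
boundary values, so it is $C^1$ up to $t=0$. In particular $|z_t|=|\Phi_s|$
tends to zero there. Extend $z$ evenly and $h$ oddly in $t$. Then $f_t$ is
continuous across $t=0$, and $f$ is a Lipschitz weak solution of
$\Delta f=-f_s\times f_t$ for $|t|<\mu/2$. It is therefore smooth, and it is
weakly conformal. The Hopf boundary lemma gives $h_t>0$ at $t=0$. So $f$ is an
immersion there, with vertical tangent plane.
\end{proof}

This half is a one-holed torus. By Corollary~\ref{double} its double is a
surface $\Sigma\in\M$, and $\Psi(\Sigma)=T$. Thus $\Psi$ is surjective.

\section{Continuity}

Suppose $\Sigma_j\to\Sigma$ in $\M$. Since $dh\ne0$ along the mirror curve, we
may parametrize the upper halves by the same $\bar D$. The polar coordinates
of Lemma~\ref{cone} then converge smoothly on a closed collar of $\partial D$,
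and so $r_j/r\to1$ smoothly there. It follows that the quadratic forms
$\sigma_j$ and $\sigma$ have ratio tending uniformly to one on $D$. Hence
$\Psi(\Sigma_j)\to\Psi(\Sigma)$.

Conversely, suppose that $T_j=\Psi(\Sigma_j)$ converges to $T$. As $\Psi$ is
continuous and injective, it is enough to find a subsequence of $\Sigma_j$
converging in $\M$. Below, $c$ denotes various positive constants independent
of $j$.

The areas $L_j$ converge to the area $L>0$ of $T$, so the cone angles converge
too. A shortest geodesic loop at the conical point of $T_j$ has length at
least $c$. Indeed, either it is essential in the torus, or it bounds a smooth
disk and develops to a closed geodesic. So one radius $r_0$ serves for all $j$
in the proof of Lemma~\ref{open}, and $\{r\ge r_0\}$ has $\sigma_j$-area at
least $c$.

We bound the moduli $\mu_j$ on both sides. The $t$-derivative of
$\int h_j\,ds$ equals the $\sigma_j$-area of the part of $T_j$ beyond the
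circle at level $t$, so it is at least $c$. Since $h_j\le r_0$ on the annulus,
$\mu_j\le r_0/c$. For the lower bound, pull $h_j$ back by the exponential map
at a point $q$ to the spherical disk of radius $r(q)$. Compare it with the
solution $2\cos(d/2)-2\cos(r(q)/2)$ of~\eqref{BI}, where $d$ is the distance
from the center. With Proposition~\ref{ineq} this gives
$$\nu_j\ \ge\ h_j/2\ \ge\ 1-\cos(r/2).$$
As $\sigma_j\le g_j\le\nu_j^{-2}\sigma_j$, the two metrics are uniformly
comparable on $\{r_0/2\le r\le r_0\}$. Hence $\mu_j\ge c$.

By~\eqref{lip} and elliptic estimates, a subsequence of the $f_j$ converges
smoothly, after horizontal translations, on a fixed collar of the mirror
curve. For $t>0$ the limit height is nonnegative and superharmonic, and
$\int h_t\,ds=L$ along $t=0$. By the Hopf boundary lemma there is $t_0>0$ such
that the limit is an immersion for $|t|\le t_0$, with $h>0$ for $0<t\le t_0$.
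On the part of the upper half beyond $t=t_0$, the minimum principle gives
$h_j\ge c$. There Proposition~\ref{ineq} yields $\nu_j\ge c/2$ and
$\frac12+k_j\le1/c$.

So the second fundamental forms of the $\Sigma_j$ are uniformly bounded. Their
diameters are bounded, because $r<\pi$ and $g_j\le\nu_j^{-2}\sigma_j$, and
their areas are at least $2L_j$. By Cheeger--Gromov compactness and elliptic
estimates, a subsequence of $(\Sigma_j,g_j,df_j)$ converges smoothly. The
bounds on $h_j$ and $\nu_j$ show that the limit is the double of a one-holed
torus half. It lies in $\M$ by Corollary~\ref{double}. This finishes the proof
of the theorem.
\qed

\section{Symmetry and the isoperimetric problem}

We recall what Eremenko, Mondello and Panov~\cite{emp} prove about spherical
tori of cone angle $2\pi\theta$, where $\theta>1$. Call a torus \emph{even} if
the conformal involution fixing its conical point is an isometry.
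\begin{itemize}
\item If $2m-1<\theta<2m+1$ for an integer $m\ge1$, every torus is even. The
tori of this angle form a connected surface of genus
$\lfloor(m^2-6m+12)/12\rfloor$ with $m$ punctures.
\item If $\theta=2m+1$, the tori form $\lceil m(m+1)/6\rceil$ connected
three-parameter families. In each family the even tori form a two-parameter
subfamily.
\item Every even torus is obtained by gluing two copies of a spherical
triangle along corresponding sides. The triangles are immersed, and may have
arbitrarily large angles.
\end{itemize}
Every spherical triangle gives a torus by this gluing, and the space of
spherical triangles is connected~\cite{eg}.

\begin{corollary}\label{sym}
The moduli space $\M$ is connected. Every length $L>0$ of the mirror curve
occurs.
\begin{enumerate}
\item If $4\pi(m-1)<L<4\pi m$, all surfaces with this $L$ are centrally
symmetric. They are parametrized by a connected surface of genus
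$\lfloor(m^2-6m+12)/12\rfloor$ with $m$ punctures.
\item If $L=4\pi m$, the surfaces form $\lceil m(m+1)/6\rceil$ connected
three-parameter families. Outside a two-parameter subfamily of each, they have
no center of symmetry.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $\theta=1+L/2\pi$. By the facts just quoted, the even tori form a
connected set which meets every component of $\T$, so $\T$ is connected. It
remains to see that $\Sigma$ is centrally symmetric exactly when
$\Psi(\Sigma)$ is even.

If the involution is an isometry, it preserves $h$ by Proposition~\ref{inj}.
By Lemma~\ref{cousin}(b) it is induced by a horizontal motion. It has fixed
points in $D$, with differential $-I$, so this motion is a half-turn about a
vertical axis. Composing with the mirror gives a central symmetry. Conversely,
a center of symmetry lies in the mirror, and so yields such a half-turn. This
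induces an oriented isometry of $\Psi(\Sigma)$ which fixes the conical point
and acts by $-1$ on $H_1\cong\Lambda$. That isometry is the conformal
involution.
\end{proof}

In particular, every surface in $\M$ can be deformed within $\M$ to either of
Lawson's original examples. The surfaces of interest for the isoperimetric
problem all lie in the first interval of lengths.

\begin{corollary}
If $\Sigma\in\M$ is stable under volume-preserving variations, then $L<4\pi$.
Every isoperimetric region in the product of a flat two-torus and a line is
centrally symmetric. Unless it is a ball, a cylinder or a slab, it is
determined up to similarity by a spherical triangle of area less than $2\pi$.
\end{corollary}

\begin{proof}
We use the balancing argument of Hersch, as applied to stable surfaces
in~\cite{rr}. There is a conformal map $\phi\colon\Sigma\to\S^2$ of degree
two, and after a M\"obius transformation its coordinates have mean zero.
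Stability and Gauss--Bonnet give
$$\area(\Sigma)+8\pi=\int_\Sigma|A|^2\le\int_\Sigma|\nabla\phi|^2=16\pi .$$
Hence $L=\int_D\nu<\frac12\area(\Sigma)\le4\pi$.

The boundary of an isoperimetric region is embedded and stable. Unless the
region is a ball, a cylinder or a slab, its boundary is connected, of genus
two, and of nonzero mean curvature~\cite{rr,ros}. After scaling it lies in
$\M$, with $L<4\pi$. So it is centrally symmetric by Corollary~\ref{sym}, and
its spherical torus is glued from two copies of a triangle of area $L/2$.
\end{proof}

We have not determined which surfaces in $\M$ are embedded, or which are
stable. Lemma~\ref{cone} and the proof of Proposition~\ref{inj} apply
unchanged in higher genus, so every almost embedded doubly periodic \cmc/
surface with compact quotient is determined by a closed spherical surface with
conical points. Our proof that the periods close, however, needs a torus with
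just one such point. To describe the image of the classifying map in higher
genus remains an open problem.

\end{document}
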